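\documentclass[12pt]{amsart}
\usepackage{amssymb}
\title{W*-Superrigidity of $\mathrm{Out}(\mathbb F_N)$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newcommand{\G}{\Gamma}
\newcommand{\F}{{\mathbb F}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\B}{{\mathbb B}}
\newcommand{\LL}{{\mathcal L}}
\newcommand{\MM}{{\mathcal M}}
\newcommand{\A}{{\mathcal A}}
\newcommand{\FF}{{\mathcal F}}
\newcommand{\hh}{{\mathcal H}}
\newcommand{\Sp}{{\mathcal S}}
\newcommand{\RR}{{\mathcal R}}
\newcommand{\WW}{{\mathcal W}}
\newcommand{\Out}{\mathrm{Out}}
\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\Inn}{\mathrm{Inn}}
\newcommand{\Tr}{\mathrm{Tr}}
\newcommand{\Prob}{\mathrm{Prob}}
\begin{document}
\begin{abstract}
We prove that, for $N\ge5$, the $\mathrm{II}_1$ factor of $\Out(\F_N)$, or of any of its finite index subgroups, determines the group, even up to amplification. Thus Connes' rigidity conjecture holds for these property (T) groups. More generally, every countable group which is von Neumann equivalent to $\Out(\F_N)$ is virtually isomorphic to it. The proof is based on an iterated form of solidity.
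\end{abstract}
\maketitle

\section{Introduction}
A countable group $\G$ is called \emph{W*-superrigid} if every countable group $\Lambda$ with $\LL\Lambda\cong\LL\G$ is isomorphic to $\G$. Connes \cite{connes} conjectured that ICC groups with property (T) are distinguished by their von Neumann algebras. Popa \cite{popaicm} proposed a stronger form, which allows amplifications and describes all isomorphisms. The outer automorphism group $\Out(\F_N)$ of the free group is ICC, and it has property (T) for $N\ge5$ \cite{kno,kkn}. We prove the stronger form for this group.

\begin{thm}\label{main}
Let $N\ge5$ and let $\G_0$ be a finite index subgroup of $\Out(\F_N)$. Let $\Lambda$ be any countable group, $t>0$, and $\theta\colon\LL\Lambda\to(\LL\G_0)^t$ a $*$-isomorphism. Then $t=1$, and there are an isomorphism $\delta\colon\Lambda\to\G_0$, a character $\chi$ of $\Lambda$ and a unitary $w\in\LL\G_0$ such that
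\[
\theta(\lambda_s)=\chi(s)\,w\lambda_{\delta(s)}w^*\qquad(s\in\Lambda).
\]
\end{thm}

In particular, the factors $\LL\Out(\F_N)$, $N\ge5$, are pairwise non-isomorphic and have trivial fundamental group.

The first W*-superrigid groups were found by Ioana, Popa and Vaes \cite{ipv}, and the first with property (T) by Chifan, Ioana, Osin and Sun \cite{cios}. These are groups of wreath product type. Connes' conjecture is now known to fail in general, by independent work of OpenAI and of Zhou \cite{zhou}. On the other hand, a recent preprint of OpenAI \cite{oai} proves it for lattices in products of simple groups with property (T) over local fields of characteristic zero. That proof relies on the ambient algebraic group, and $\Out(\F_N)$ is not linear for $N\ge4$.

For $\Out(\F_N)$, the closest earlier result is the measure equivalence superrigidity theorem of Guirardel and Horbez \cite{ghme}, valid for $N\ge3$. It followed the theorems of Furman \cite{furman} for lattices and Kida \cite{kida} for mapping class groups. Ishan, Peterson and Ruth \cite{ipr} introduced \emph{von Neumann equivalence}, which is implied both by measure equivalence and by isomorphism of group von Neumann algebras. We obtain superrigidity for this relation.

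\begin{thm}\label{vne}
Let $N\ge5$. If a countable group $\Lambda$ is von Neumann equivalent to $\Out(\F_N)$, then there is a homomorphism $\Lambda\to\Out(\F_N)$ with finite kernel and image of finite index.
\end{thm}

The starting point is Ozawa's proof of solidity \cite{ozawa}. Averaging over one of two commuting objects gives something invariant under the other, and an amenable boundary turns this invariance into amenability. As in \cite{op}, this bounds the number of commuting non-amenable subgroups. We apply the argument repeatedly along a filtration of $\Out(\F_N)$. The resulting bound is $2N-4$, and equality singles out the stabilizers of certain splittings of $\F_N$. For actual subgroups these two facts are due to Horbez--Wade \cite{hw} and Bridson--Wade \cite{bw}.

From the equality case we construct a quantum automorphism of a graph of splittings, and we show that its entries commute. We conclude with a noncommutative version of Furman's self-coupling argument. The use of commutation in a shared tensor slot for that last step also appears in \cite{oai}.

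\section{Preliminary Results on $\Out(\F_N)$}\label{out}

One-edge free splittings of $\F_N$ correspond to isotopy classes of essential spheres in $M_N=\#_N(S^1\times S^2)$, and compatible splittings to disjoint spheres \cite{hatcher}. A sphere counts as disjoint from itself. At most $3N-3$ distinct spheres are pairwise disjoint. A \emph{rose} is a set of disjoint spheres, its \emph{petals}, with connected complement. Equivalently, their classes in $H_2(M_N;\Z/2)$ are linearly independent. The two sides of a petal are \emph{opposite half-petals}.

Let $G_{n,m}$ be the group of $m$-tuples of automorphisms of $\F_n$ having the same outer class, with $G_{n,0}=\Out(\F_n)$. Let $\pi_j\colon G_{n,m}\to\Aut(\F_n)$ be the $j$-th coordinate. Forgetting it gives a surjection onto $G_{n,m-1}$. Its kernel, a copy of $\Inn(\F_n)$, is the $j$-th \emph{twist group}.

For a rose with $r\le N-2$ petals, the subgroup of $\Out(\F_N)$ fixing every half-petal is $G_{N-r,2r}$ \cite{levitt}. If the rose is $\F_N=A*\langle x_1,\dots,x_r\rangle$, its twist groups are $\{x_i\mapsto x_ia\}_{a\in A}$ and $\{x_i\mapsto ax_i\}_{a\in A}$.

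Let $\Sp$ be the set of non-separating spheres, $\RR$ the set of roses with $N-2$ petals, and $\WW$ the set of twist groups of members of $\RR$. Thus $\WW$ consists of the rank two free factors of the twist groups of single spheres. We call a $\G$-set $I$ \emph{separated} if no stabilizer $\G_i$ has a finite orbit in $I$ other than $\{i\}$.

\begin{lem}\label{twist}
Let $N\ge4$.
\begin{enumerate}
\item A non-abelian subgroup $L$ of a twist group of $S\in\Sp$ determines $S$, which we denote by $S(L)$. Every sphere with a finite $L$-orbit is disjoint from $S$.
\item Distinct members of $\WW$ have cyclic intersection.
\item The $\Out(\F_N)$-sets $\Sp$, $\RR$ and $\WW$ are separated.
\end{enumerate}
\end{lem}
\begin{proof}
(1) Write $\F_N=A*\langle x\rangle$ and $t_w\colon x\mapsto xw$. Choose $t_{w_k}\in L$ so that $w_k$ and $w_k^{-1}$ converge to points of $\partial A$ with trivial stabilizer. This excludes only countably many limit points, so it can be arranged for two spheres at once. For each $a\ne1$ the cancellation in $w_kaw_k^{-1}$ stays bounded. Hence, for every tree $T$ in Outer space, $T\cdot t_{w_k}$ converges projectively to the tree of $S$. So $L$ determines $S$.

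If a finite index subgroup of $L$ fixes $S'$, choose the $t_{w_k}$ in it and let $T$ refine $S'$. Compatibility passes to limits \cite[Appendix A]{gul}, so $S'$ is disjoint from $S$.

(2) The two twist groups of a sphere meet trivially, and distinct rank two free factors of a free group have cyclic intersection. Now use (1).

(3) Let $S'$ be disjoint from a rose with vertex group $A$, and not a petal. It is described by an $A$-tree together with an attaching vertex for each half-petal, modulo the diagonal action of $A$. A twist group translates one of these vertices by $A$. If the tree is a non-trivial splitting of $A$, each twist group therefore gives $S'$ an infinite orbit. Otherwise at least two half-petals are attached to a vertex with trivial stabilizer, and each of their twist groups does so.

Together with (1), this shows that $\RR$ is separated. It also shows that each twist group of a single sphere $S$ has a finite orbit on no other sphere, so $\Sp$ is separated. Finally, the normalizer of $W\in\WW$ contains $W$ and the twist group on the other side of $S(W)$. So if $W'\in\WW$ has a finite orbit under it, then $S(W')=S(W)$. Malnormality of proper free factors then gives $W'=W$.
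\end{proof}

For $S,S'\in\Sp$ we write $S\sim S'$ if they form a rose with two petals. Horbez and Wade, building on work of Aramayona--Souto and Pandit, proved the following.

\begin{thm}[{\cite[Section 3]{hw}}]\label{graph}
For $N\ge3$, the natural map from $\Out(\F_N)$ to the automorphism group of the graph $(\Sp,\sim)$ is an isomorphism.
\end{thm}

We say that a countable group $L$ acts \emph{amenably} on a standard Borel space $Y$ if, for each quasi-invariant probability measure, there are Borel maps $m_k\colon Y\to\Prob(L)$ with $\|m_k(sy)-sm_k(y)\|_1\to0$ almost everywhere for all $s\in L$. This passes to subgroups. A hyperbolic group acts amenably on its Gromov compactification \cite[Section 5.3]{bo}.

Let $\FF=\{[A_1],\dots,[A_r]\}$ be a proper, possibly empty, free factor system of $\F_n$, where $n\ge3$. Let $O_\FF\le\Out(\F_n)$ be the subgroup preserving each $[A_i]$, and $O^t_\FF$ the kernel of $O_\FF\to\prod\Out(A_i)$. The system is \emph{sporadic} in the following two cases \cite{levitt}.
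\begin{itemize}
\item $r=2$ and $\F_n=A_1*A_2$. Then $O_\FF=\Aut(A_1)\times\Aut(A_2)$.
\item $r=1$ and $\F_n=A_1*\Z$. Then $O_\FF$ contains $G_{n-1,2}$ with index two.
\end{itemize}
For the other systems we need the following known results.

\begin{thm}\label{relative}
Let $\FF$ be non-sporadic. Let $X$ be the relative free factor graph, as defined in \cite{ghb}, with a base vertex $o$. Let $I$ be the set of conjugacy classes of proper non-peripheral free factors relative to $\FF$. Let $\overline{\mathcal O}$ be the compactified projectivized relative Outer space, with an interior base point $T_0$.
\begin{enumerate}
\item $X$ is hyperbolic, and stabilizers of elements of $I$ have bounded orbits in $X$ \cite{bf,hm}.
\item There is an $O_\FF$-equivariant Borel map from the non-arational trees in $\overline{\mathcal O}$ to the non-empty finite subsets of $I$ \cite{reynolds,horbez}.
\item If $g_kT_0$ converges to an arational tree, then $g_ko$ converges to a point of $\partial X$ which depends only on that tree \cite{br,ham,ghb}.
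\item $O^t_\FF$ acts amenably on $\partial X$ \cite[Section 6]{bgh}.
\end{enumerate}
\end{thm}

In \cite{bgh} amenability is proved for the action on arational trees. It passes to $\partial X$ because the projective trees over a boundary point form a finite-dimensional simplex \cite{ghb}, and one can average over its vertices.

\begin{lem}\label{small}
\begin{enumerate}
\item The stabilizer in $\Aut(\F_2)$ of a pair of non-commuting elements is virtually cyclic and meets $\Inn(\F_2)$ trivially.
\item Let $T$ be the Bass--Serre tree of $\F_n=A*\langle x\rangle$. Let $L\le\Aut(\F_n)$ be the preimage of the twist group $\{t_b\colon x\mapsto xb\}$. Then $L$ acts amenably on $\partial T$.
\end{enumerate}
\end{lem}
\begin{proof}
(1) View $\Out(\F_2)$ as the extended mapping class group of the punctured torus. The pair generates a subgroup containing a non-peripheral loop, and the stabilizer of such a loop is virtually cyclic. A non-abelian subgroup of $\F_2$ has trivial centralizer.

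(2) The stabilizer in $L$ of the vertex $A$ consists of the maps $\mathrm{ad}_c\,t_b$ with $b,c\in A$. The outgoing and the incoming edges at this vertex are both indexed by $h\in A$. The action on them is $h\mapsto ch$ and $h\mapsto chb^{-1}$, respectively. So two distinct edges at a vertex, one of them incoming, have cyclic common stabilizer. Hence so does every segment of length three.

Averaging over the first $k$ such segments on the ray from a base vertex to $\xi\in\partial T$ gives asymptotically equivariant maps into probability measures on segments. Since segment stabilizers are amenable, the action is amenable (as in \cite[Proposition 5.2.1]{bo}).
\end{proof}

The next lemma uses the index count of Gaboriau and Levitt \cite{gl}.

\begin{lem}\label{index}
Let $A$ be free of rank $n\ge2$ and let $\omega$ be an ultrafilter on $\Aut(A)$. Put $\omega(a)=\lim_{\phi\to\omega}\phi(a)\in A\cup\partial A$. If $\omega(a)\in\partial A$ for all $a\ne1$, then $Z=\{\omega(a):a\neq1\}$ is finite.
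\end{lem}
\begin{proof}
Let $T$ be the Cayley tree for a basis $x_1,\dots,x_n$. The group $A$ acts freely on the ultrapower $T^\omega$ by $a\cdot(y_\phi)=(\phi(a)y_\phi)$. By hypothesis, distinct vertices of $T\subset T^\omega$ lie in distinct orbits.

Let $K\subset T^\omega$ be the convex hull of $B\cdot1$, where $B$ is a ball in $A$, and let $K_i=K\cap x_i^{-1}K$. These are ultraproducts of finite trees with boundedly many leaves. So their valence functions satisfy $\sum(v_K-2)=\sum(v_{K_i}-2)=-2$, with finitely many nonzero terms.

Join $y$ to $x_iy$ whenever $y\in K_i$. Each component $O$ of the resulting graph lies in one orbit, and is a tree by freeness. Put
\[
j(O)=2+\sum_{y\in O}(v_K(y)-2)-\sum_i\sum_{y\in O\cap K_i}(v_{K_i}(y)-2),
\]
so that $\sum_O(j(O)-2)=2n-2$. Take a finite subtree $O_0\subset O$ carrying all the nonzero terms. The edge germs of $K$ at points of $O_0$, joined by the $x_i$ in the same way, form a graph immersed in $O_0$. It is thus a forest whose components embed in $O_0$. By Euler's formula it has $j(O)$ components. Hence $j(O)\ge v_K(y)$ for all $y\in O_0$.

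All leaves of $K$ lie in the single component containing $B\cdot1$, so $j(O)\geq2$ for every other component. Therefore the branch points of $K$ lie in at most $2n-1$ orbits. Letting $B$ grow, we see that the convex hull of $Z\cup\{1\}$ in $T$ has at most $2n-1$ branch points. Since $T$ is locally finite, $Z$ is finite.
\end{proof}

\section{Preliminary Results on Couplings}

Let $P$ and $G$ be countable groups. A \emph{$(P,G)$-system} is a nonzero von Neumann algebra $\MM$ with a faithful normal semifinite trace $\Tr$ and a trace preserving action $\sigma$ of $P\times G$, for which there is $f\in\MM_+$ with
\[
\sum_{g\in G}\sigma_g(f)=1,\qquad\Tr(f)<\infty.
\]
It is a \emph{coupling} if it is also a $(G,P)$-system. Von Neumann equivalence \cite{ipr} means that there is a coupling in which the two elements $f$ are projections.

For $K\le G$, summing translates of $f$ gives $f_K\ge0$ with $\sum_{k\in K}\sigma_k(f_K)=1$. If $f_K'$ is another such element and $x\in\MM^K$, then
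\[
\|xf_K^{1/2}\|_2^2=\sum_{k\in K}\|\sigma_k(f'_K)^{1/2}xf_K^{1/2}\|_2^2=\|f_K'^{1/2}x\|_2^2 .
\]
So $\Tr_K(x)=\Tr(f_K^{1/2}xf_K^{1/2})$ is a faithful normal trace on $\MM^K$ which does not depend on $f_K$. In particular it is $P$-invariant. The trace $\tau=\Tr_G$ is finite. For $K'\le K$ and $x\in\MM^{K'}_+$ we have
\begin{equation}\label{unfold}
\Tr_{K'}(x)=\Tr_K\Big(\sum_{k\in K/K'}\sigma_k(x)\Big).
\end{equation}

If $z\in\MM^{P\times K}$ is a nonzero projection with $\Tr_K(z)<\infty$, then $z\MM z$ is a $(P,K)$-system. We call it a \emph{subsystem}, and a \emph{corner} if $K=G$. If $L$ is normal in $G$, then $(\MM^L,\Tr_L)$ is a $(P,G/L)$-system.

For $H\le P$ and $K\le G$, let $z_H(K)$ be the join of the projections in $\MM^{H\times K}$ of finite $\Tr_K$. This is a form of Popa's intertwining \cite{popaint}. The projection $z_H(K)$ is central in $\MM^{H\times K}$ and decreasing in $H$. By \eqref{unfold}, it is increasing in $K$ and unchanged when $K$ is replaced by a finite index subgroup.

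\begin{lem}\label{orbit}
\begin{enumerate}
\item $z_H(K)z_H(K')=z_H(K\cap K')$.
\item Let $I$ be an $H$-set, and let $y_i\in\MM^K_+$, $i\in I$, satisfy $\sum y_i\le1$ and $\sigma_a(y_i)=y_{ai}$ for $a\in H$. Then $z_H(K)y_i=0$ whenever the orbit $Hi$ is infinite.
\end{enumerate}
\end{lem}
\begin{proof}
(1) Call $x\in\MM_+^{H\times K}$ \emph{$K$-bounded} if $\sum_{g\in G/K}\sigma_g(x)$ is bounded. If $\Tr_K(x)<\infty$, this sum lies in $L^1(\MM^G)$ by \eqref{unfold}, and we can cut $x$ by its spectral projections. Hence $z_H(K)$ is a strong limit of $K$-bounded contractions.

If $x$ is $K$-bounded and $x'$ is $K'$-bounded, then $x'x^2x'$ is $(K\cap K')$-bounded. So the range of $x'x$ lies under $z_H(K\cap K')$. Pass to the limit and use monotonicity.

(2) If $r\in\MM^{H\times K}$ is a projection of finite $\Tr_K$, the function $i\mapsto\Tr_K(ry_ir)$ is summable and $H$-invariant.
\end{proof}

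By a \emph{measure} on a Borel $G$-space $Y$ we always mean a countably additive map $\Psi$ from the Borel sets to $\MM_+$ with $\sigma_g\Psi(E)=\Psi(gE)$. It is \emph{unital} if $\Psi(Y)=1$. A subgroup $H\le P$ \emph{fixes} it if its values lie in $\MM^H$. Measures can be compressed to corners, and pushed forward along equivariant Borel maps $Y\to\Prob(Y')$.

By the proof above, $H$ fixes a nonzero measure on a countable $G$-set $I$ if and only if $z_H(G_i)\ne0$ for some $i\in I$.

Any measure can be normalized to become unital on the support of $\Psi(Y)$. Among the measures fixed by $H$ there is one for which this support is largest, and that support is invariant under the normalizer of $H$. This gives a dichotomy.
\begin{quote}
(D) A normal subgroup of $P$ either fixes a unital measure on $Y$, or in some corner fixes no nonzero measure on $Y$.
\end{quote}

Given $H\le P$, choose a probability measure $\mu$ with support $H$, and put $\sigma_\mu=\sum\mu(a)\sigma_a$. Let $\Xi_H$ be a point-ultraweak cluster point of $k^{-1}\sum_{j=1}^k\sigma_\mu^j$. This is a $G$-equivariant unital completely positive map. It satisfies $\sigma_\mu\Xi_H=\Xi_H$ and preserves $\tau$ on $\MM^G$.

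A measure $\iota$ on $G$ itself is a normal map $\ell_\infty G\to\MM$. Then $\Xi_H\iota$ defines a regular measure on $\beta G$. Unital measures on $G$ exist: take $\iota(\{g\})=\sigma_g(f)$.

Part (2) of the next lemma is the averaging step of \cite{ozawa}. Right invariant Borel functions play the role of a boundary which is small at infinity, as in \cite{bip}.

\begin{lem}\label{limit}
\begin{enumerate}
\item Restrict $\Xi_H\iota$ to a left invariant Borel set and push it forward to a countable $G$-set. The resulting measure is fixed by $H$.
\item If $\iota$ is unital and $F$ is a bounded right invariant Borel function on $\beta G$, then $\Xi_H\iota(F)$ is fixed by the centralizer of $H$ in $P$.
\end{enumerate}
\end{lem}
\begin{proof}
(1) The value $x$ at a point $i$ lies in $L^2(\MM^{G_i},\Tr_{G_i})$ by \eqref{unfold}, and $\sigma_\mu(x)=x$. Use strict convexity.

(2) Let $a$ centralize $H$ and put $\iota'=\sigma_a\iota$, so that $\sigma_a\Xi_H\iota=\Xi_H\iota'$. Write $f=\iota(\{1\})$, $f'=\iota'(\{1\})$ and $F_s(g)=F(gs)$. For a finite set $T\subset G$ put $r=\sum_{s\notin T}\sigma_s(f')$ and $r'=\sum_{s\notin T}\sigma_{s^{-1}}(f)$. For $F\in\ell_\infty G$,
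\[
\iota(F)-\iota'(F)=\sum_{s\in T}\sum_g(F-F_s)(g)\,\sigma_g(f\sigma_s(f'))+\sum_gF(g)\,\sigma_g(fr-r'f').
\]
Let $\psi$ be a normal state with $\psi\le C\tau$ on $\MM^G$. Such states separate the points of $\MM$. The state $\varphi=\psi\Xi_H$ satisfies the same bound. The Cauchy--Schwarz inequality and \eqref{unfold} give
\begin{multline*}
|\varphi(\iota(F)-\iota'(F))|\le\sum_{s\in T}\varphi\big(\iota(|F-F_s|^2)\big)^{1/2}\\
+C^{1/2}\|F\|_\infty\big(\|f^{1/2}r\|_2+\|r'f'^{1/2}\|_2\big).
\end{multline*}
Only finitely many Radon measures on $\beta G$ are involved, so this inequality extends to bounded Borel functions $F$. If $F$ is right invariant, the first term vanishes. The second tends to zero as $T\nearrow G$.
\end{proof}

The following is the $C^*$-algebraic argument of \cite[Lemma 5]{ozawa}, in the form we need.

\begin{lem}\label{amen}
Suppose that $H\le P$ fixes a unital measure $\Psi$ on a space $Y$ on which $L\le G$ acts amenably. Then there is an $H$-equivariant unital completely positive map $\MM\to\MM^L$.
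\end{lem}
\begin{proof}
Let $\widetilde\MM=\MM\rtimes(H\times L)\subset\B(\hh)$, with implementing unitaries $u_a$ and $v_g$. Take maps $m_k$ for the measure class of $\Psi$, and put $b_g(y)=m_k(gy)(g)^{1/2}$. For a finite set $E\subset L$, the formula
\[
\Theta_{k,E}(e_{g,h})=v_g\Psi(b_gb_h)v_h^*
\]
defines a contractive completely positive map on $\B(\ell_2E)$. Its range commutes with $D=C^*(u(H),\widetilde\MM')$. As $E\nearrow L$, the image of the compression of $\lambda_s$ tends to
\[
\Psi\big(y\mapsto\langle m_k(y)^{1/2},s\,m_k(s^{-1}y)^{1/2}\rangle\big)\,v_s ,
\]
and this tends to $v_s$ as $k\to\infty$. Hence $\lambda_s\otimes d\mapsto v_sd$ extends to a $*$-homomorphism on $C^*_\lambda L\otimes_{\min}D$.

By Arveson's theorem, extend it to a unital completely positive map $\Theta$ on $C^*_\lambda L\otimes_{\min}\B(\hh)$. For $x\in\MM$, the operator $\Theta(1\otimes x)$ commutes with $v(L)$ and with $\widetilde\MM'$, and depends $H$-equivariantly on $x$. Compose with the canonical expectation $\widetilde\MM\to\MM$.
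\end{proof}

\section{Commuting Subgroups}

In this section $H_1,\dots,H_k$ are pairwise commuting normal subgroups of $P$.

\begin{lem}\label{hyp}
Let $G$ act on a countable hyperbolic graph $X$ with base vertex $o$. Let $B\subset\beta G$ be the Borel set of ultrafilters along which $go$ converges to a point of $\partial X$. Let $I$ be a countable $G$-set whose stabilizers have bounded orbits in $X$. Assume that there is an equivariant Borel map from $\beta G\setminus B$ to the non-empty finite subsets of $I$.

If $P$ fixes no nonzero measure on $I$, then in some corner all but at most one of the $H_i$ fix unital measures on $\partial X$.
\end{lem}
\begin{proof}
The set $B$ and the limit map $B\to\partial X$ are right invariant. Suppose that in some corner some $H_a$ fixes no nonzero measure on $I$. Take a unital $\iota$ there. By Lemma \ref{limit}(1), $\Xi_{H_a}\iota$ is concentrated on $B$. By Lemma \ref{limit}(2), its image on $\partial X$ is fixed by every $H_i$ with $i\ne a$.

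Otherwise, in every corner each $H_i$ fixes a nonzero measure $\Psi$ on some orbit $G/K\subset I$. By (D), it suffices to produce from $\Psi$ a nonzero measure on $\partial X$ fixed by $H_i$. Put $x=\Psi(\{K\})$. The formula $\iota(\{g\})=\sigma_g(x^{1/2}f_Kx^{1/2})$ defines a measure on $G$ whose image on $G/K$ is $\Psi$. The measure $\Xi_P\iota$ is nonzero because $\Xi_P$ preserves $\tau$. It is concentrated on $B$ by Lemma \ref{limit}(1).

Since $K$ has bounded orbits in $X$, the set $B$ and the limit map factor through $\beta(G/K)$. So the image of $\Xi_P\iota$ on $\partial X$ is an image of $\Xi_P\Psi$. The latter takes values in $\MM^{H_i}$, because $H_i$ is normal in $P$.
\end{proof}

By Theorem \ref{relative}, the geometric hypotheses of Lemma \ref{hyp} hold for the relative free factor graph. They also hold for a tree, with $I$ its vertex set. Indeed, if $go$ does not converge to an end along $\omega$, there is a unique vertex all of whose branches are $\omega$-null.

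\begin{lem}\label{aut}
Let $A$ be a free group of finite rank at least two, and $\pi\colon G\to\Aut(A)$ a homomorphism. If $H\le P$ fixes no nonzero measure on the set of non-commuting pairs in $A$, then its centralizer fixes a unital measure on $\partial A$.
\end{lem}
\begin{proof}
For $\omega\in\beta G$ put $\omega(a)=\lim_{g\to\omega}\pi(g)(a)$. The sets
\[
Z(\omega)=\{\omega(a):a\ne1\},\qquad V(\omega)=\{1\}\cup(Z(\omega)\cap A)
\]
are left equivariant and right invariant, and $V(\omega)$ is a subgroup of $A$. Let $\iota$ be unital. For each non-commuting pair $(a,a')$, apply Lemma \ref{limit}(1) to the map $\omega\mapsto(\omega(a),\omega(a'))$, on the set where both entries lie in $A$. That set is therefore null for $\Xi_H\iota$. So $V(\omega)$ is cyclic almost everywhere.

If $V(\omega)$ is trivial, assign to $\omega$ the set $Z(\omega)$, which is finite by Lemma \ref{index}. Otherwise assign the two ends of $V(\omega)$. Push forward along the uniform probability measure on these finite sets, and apply Lemma \ref{limit}(2).
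\end{proof}

A \emph{$k$-system over} a group $Q$ is a $(P,G)$-system with $G\le Q$, together with subgroups $H_1,\dots,H_k$ as above, none of which fixes a state on $\MM$. Subsystems of $k$-systems are $k$-systems. Over the trivial group $k=0$, since the trace is then finite. By Lemma \ref{amen}, the same holds over any amenable group.

We say that $Q$ has \emph{depth at most $d$} if, for every group $Q'$ and every $k\ge d$, the existence of a $k$-system over $Q\times Q'$ implies that of a $(k-d)$-system over $Q'$. Depth is subadditive on direct products and does not increase on passing to subgroups.

Suppose that a normal subgroup $L\le Q$ acts amenably on a $Q$-space $Y$, and that all but $c$ of the $H_i$ fix unital measures on $Y$. By Lemma \ref{amen}, these $H_i$ fix no state on $\MM^{L\cap G}$. So $\MM^{L\cap G}$ is a $(k-c)$-system over $(Q/L)\times Q'$. We say that $L$ is \emph{removed at cost $c$}.

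For $n\geq2$ put $d(n,m)=2n-4+m$, except that $d(2,0)=1$. Put $d(1,m)=0$.

\begin{prop}\label{depth}
\begin{enumerate}
\item $G_{n,m}$ has depth at most $d(n,m)$.
\item Let $N\ge3$. If a $(P,\Out(\F_N))$-system is a $(2N-4)$-system, then $P$ fixes a nonzero measure on $\RR$.
\end{enumerate}
\end{prop}
\begin{proof}
\emph{Twist groups.} After passing to a corner, each twist group of $G_{n,m}$ can be removed at cost one. Let $G$ act on $\partial\F_n$ through $\pi_j$. Either every $H_i$ fixes a unital measure on $\partial\F_n$, or by (D) there is a corner in which some $H_a$ fixes no nonzero one. In the second case $H_a$ fixes no nonzero measure on non-commuting pairs either, since a non-trivial element has an attracting point. Lemma \ref{aut} then applies to all $H_i$ with $i\neq a$.

\emph{The case $n=2$.} Let $\overline Q$ be the Gromov compactification of $Q=\Out(\F_2)$. Consider a system over $Q\times Q'$ or over $\Aut(\F_2)\times Q'$. If every $H_i$ fixes a unital measure on $\overline Q$, then $Q$ can be removed at no cost, and $\Inn(\F_2)$ costs at most one.

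Otherwise, in some corner, some $H_a$ fixes no nonzero measure on $\overline Q$. By Lemma \ref{limit}, the other $H_i$ fix a unital measure on $\partial Q$. In the case of $\Aut(\F_2)$, the stabilizer of a non-commuting pair is amenable by Lemma \ref{small}(1), so it preserves a probability measure on $\overline Q$. Hence $H_a$ fixes no nonzero measure on such pairs. By Lemma \ref{aut}, the other $H_i$ also fix a unital measure on $\partial\F_2$. So the two removals together lose only $H_a$.

Thus $\Out(\F_2)$ and $\Aut(\F_2)$ have depth at most one. Since $G_{2,m}\le\Aut(\F_2)^m$ for $m\ge1$, assertion (1) holds for $n=2$. The group $G_{1,m}$ is finite.

\emph{Induction.} Let $n\ge3$, and consider a $k$-system over $G_{n,m}\times Q'$. Choose a proper free factor system $\FF$ of $\F_n$ which is maximal subject to $z_P(G_\FF)\neq0$. Here $G_\FF$ is the preimage of $O_\FF$ in $G$. This is possible because the empty system qualifies and chains of systems have bounded length. Pass to a subsystem over $G_\FF$ and remove the $m$ twist groups. We obtain a $(k-m)$-system over $O_\FF\times Q'$. Let $n_i$ be the ranks of the factors in $\FF$.

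If $\FF$ is non-sporadic, then by maximality $P$ fixes no nonzero measure on the set $I$ of Theorem \ref{relative}. By Lemma \ref{hyp} and Theorem \ref{relative}(4), $O_\FF^t$ can be removed at cost one. We have $n_i\le n-2$ and $\sum n_i\le n$, and $d(n_i,0)\le2n_i-3$ when $n_i\ge2$. It follows that $\sum d(n_i,0)\le2n-6$. The total cost is at most $m+2n-5$.

If $\F_n=A_1*A_2$, the total cost is at most
\[
m+d(n_1,1)+d(n_2,1)\le m+2n-5.
\]

If $\F_n=A_1*\Z$ and $\FF=\{[A_1]\}$, pass to the index two subgroup $G_{n-1,2}$. The total cost is at most $m+d(n-1,2)=m+2n-4$. This proves (1).

\emph{The case of equality.} Let $Q'$ be trivial and $k=d(n,m)$, with $n\geq3$. Only the last case can occur. Return to the subsystem over $G_\FF$, before any removal, and pass to the subgroup preserving the two half-petals. Through each $\pi_j$, the group acts on the Bass--Serre tree $T$ of $A_1*\Z$.

We claim that $P$ fixes a nonzero measure on the vertices of $T$. If not, Lemma \ref{hyp} shows that in some corner all but one of the $H_i$ fix unital measures on $\partial T$. Remove the $m-1$ twist groups other than the $j$-th. Then remove the group $L$ of Lemma \ref{small}(2), at cost one. What remains is a $(2n-4)$-system over $G_{n-1,1}$, which contradicts $d(n-1,1)=2n-5$.

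We may therefore pass to a subsystem over a vertex stabilizer, for $j=1,\dots,m$ in turn. If $G_{n,m}$ is the group fixing the half-petals of a rose, blow up the vertex of that rose to $T$ and attach the half-petals at the chosen vertices. This gives a rose with one more petal, and we have reached a $k$-system over the corresponding group $G_{n-1,m+2}$. Since $d(n-1,m+2)=d(n,m)$, we can start from $G_{N,0}$ and continue until $n=2$. This proves (2).
\end{proof}

\section{Proof of The Theorems}

Let $N\ge5$ and $\G=\Out(\F_N)$. The main step is the following.

\begin{thm}\label{taut}
Every coupling $\MM$ of $\G$ with itself contains projections $E(\phi)$, $\phi\in\G$, with sum $1$ and $\sigma_{(g,h)}E(\phi)=E(g\phi h^{-1})$.
\end{thm}

Fix such a coupling. In $z_H(K)$, the group $H$ lies in the first copy of $\G$ and $K$ in the second. Every statement has a \emph{mirror} version, with the two copies exchanged. A non-amenable subgroup of the first copy fixes no state on $\MM$, because $\MM$ contains an equivariant unital positive image of $\ell_\infty\G$.

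A \emph{matching} of a $\G$-set $I$ is a family $p_{i,j}\in\MM_+$, $i,j\in I$, with $\sigma_{(g,h)}p_{i,j}=p_{gi,hj}$ and $\sum_jp_{i,j}=1$. In a mirror matching the sums over $i$ equal $1$ instead. Each of our constructions of a matching also produces a mirror matching.

\begin{lem}\label{match}
Let $I$ be separated, $p$ a matching and $q$ a mirror matching. Then $p_{i,j}=q_{i,j}=z_{\G_i}(\G_j)$. Thus $p$ is a matrix of projections whose rows and columns sum to $1$.
\end{lem}
\begin{proof}
By \eqref{unfold}, $p_{i,j}\le z_{\G_i}(\G_j)$. By Lemma \ref{orbit}(2), $z_{\G_i}(\G_j)q_{i',j}=0$ for $i'\ne i$, so $z_{\G_i}(\G_j)\le q_{i,j}$. The mirror argument gives $q_{i,j}\le p_{i,j}$.
\end{proof}

We match in turn the three separated sets of Lemma \ref{twist}. For $R\in\RR$, let $\G_R^0\cong G_{2,2N-4}$ be the group fixing its half-petals $e$, and let $W_e$ be its twist groups. They make every $\G^0_R\times\G$-invariant corner of $\MM$ into a $(2N-4)$-system. By Proposition \ref{depth}(2) and (D), $\G_R^0$ fixes a unital measure on $\RR$. Average it over $\G_R/\G_R^0$ and translate by $\G$. This gives a matching $(p_{R,R'})$, to which Lemma \ref{match} applies.

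\begin{lem}\label{twmatch}
The projections $p_{W,W'}=z_W(W')$ form a matching of $\WW$. For $R\in\RR$, the row of $R$ and the rows of its twist groups commute. The projections
\[
p_{R,R'}\prod_ep_{W_e,W_{\kappa(e)}}
\]
sum to $1$, where $R'\in\RR$ and $\kappa$ runs over the bijections from the half-petals of $R$ to those of $R'$. Such a projection vanishes unless $\kappa$ preserves opposite pairs.
\end{lem}
\begin{proof}
Work first in $p_{R,R'}\MM p_{R,R'}$, assumed nonzero. By Lemma \ref{match}, this is a coupling of $P=\G^0_R$ with $G=\G^0_{R'}\cong G_{2,m}$, where $m=2N-4$. For half-petals $e$ of $R$ and $j$ of $R'$ put
\[
s_{e,j}=1-z_{W_e}(\ker\pi_j).
\]
These are central projections of the $P\times G$-fixed algebra.

We claim that in the corner $s_{e,j}$, the group $W_e$ fixes no nonzero measure on non-commuting pairs, for the action through $\pi_j$. Let $C\le\Aut(\F_2)$ be the stabilizer of such a pair, and put
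\[
z=z_{W_e}(\pi_j^{-1}C)-z_{W_e}(\ker\pi_j).
\]
If $C$ is finite, then $z=0$. Otherwise, by Lemma \ref{small}(1), $C$ is virtually generated by some $\phi$ of infinite order in $\Out(\F_2)$. The subgroup $\mathrm{Per}(\phi)$ of periodic elements has infinite index in $\F_2$. If the conjugates of $C$ by $\mathrm{ad}_g$ and $\mathrm{ad}_{g'}$ have infinite intersection, then some non-trivial power of $\phi$ fixes $g^{-1}g'$.

By Lemma \ref{orbit}(1), the translates of $z$ by representatives of $\F_2/\mathrm{Per}(\phi)$, viewed in the $j$-th twist group, are therefore mutually orthogonal. They are $P$-invariant, and $\Tr_P$ is finite and $G$-invariant. So $z=0$, which proves the claim.

Suppose that $s_{e,j}s_{e',j}\neq0$ with $e\ne e'$. By Lemma \ref{aut}, in this corner all $m$ twist groups of $R$ fix unital measures on $\partial\F_2$. Then $W_j$ can be removed at no cost. This gives an $m$-system over $G_{2,m-1}$, contrary to Proposition \ref{depth}. So $\sum_es_{e,j}\le1$.

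On the other hand, $\prod_j(1-s_{e,j})=z_{W_e}(\{1\})=0$, so $\sum_js_{e,j}\ge1$. Hence all these sums equal $1$, and
\[
s_{e,j}=\prod_{l\ne j}(1-s_{e,l})=z_{W_e}(W_j).
\]

Return to $\MM$. We have $s_{e,j}=p_{R,R'}p_{W_e,W_j}$, so the projections in the statement sum to $1$. For $W'\ne W''$ we have $z_W(W')z_W(W'')=z_W(W'\cap W'')=0$, by Lemma \ref{twist}(2) and because there is no $1$-system over a cyclic group. So the $p_{W,W'}$ form a matching. Each $p_{W_e,W'}$ is a sum of projections from the statement, which proves the commutation.

It remains to treat opposite pairs. For a set $J$ of three half-petals of $R$, let $\G^J$ be the intersection of the normalizers of the $W_e$ with $e\notin J$.

If $J$ contains no opposite pair, then $\G^J$ fixes every petal of $R$, by Lemma \ref{twist}(1). If $J$ contains an opposite pair, then $\G^JR$ is infinite. Indeed, in suitable coordinates $J$ consists of both ends of $x_1$ and the right end of $x_2$. The automorphism $x_2\mapsto x_2x_1$ then lies in $\G^J$, and gives the petal dual to $x_1$ an infinite orbit.

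Assume that the projection of $(R',\kappa)$ is nonzero. By Lemmas \ref{match} and \ref{orbit}(1), it lies under $z_{\G^J}(\G^{\kappa J})$. If $\G^{\kappa J}$ fixes $R'$, apply Lemma \ref{orbit}(2) to the column of $R'$. It shows that $\G^JR$ is finite. Thus $\kappa$ sends triples containing an opposite pair to triples containing an opposite pair. There are at least three petals, so two half-petals are opposite exactly when every triple containing them contains an opposite pair. Hence $\kappa$ preserves opposite pairs.
\end{proof}

\begin{lem}\label{spmatch}
There is a matching $(p_{S,S'})$ of $\Sp$ with the following property. If $S_1,\dots,S_r$ form a rose and $r\le3$, then their rows commute, and $\prod_ip_{S_i,S_i'}=0$ unless $S_1',\dots,S_r'$ form a rose with $r$ petals. The same holds with rows and columns exchanged.
\end{lem}
\begin{proof}
For $W\in\WW$ put $q_W(S')=\sum_{S(W')=S'}p_{W,W'}$. This is a unital projection valued measure on $\Sp$, fixed by the normalizer of $W$. By Lemma \ref{twmatch}, $q_{W_e}=q_{W_{\bar e}}$ for opposite half-petals $e,\bar e$ of a rose.

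Let $S(W_1)=S(W_2)=S$. Replacing $W_2$ by its opposite in some rose if necessary, we may assume that $W_1$ and $W_2$ lie on different sides of $S$. Then they commute, so $W_1$ fixes $q_{W_2}$. By Lemma \ref{match}, $p_{W_1,W'}$ coincides with its mirror version. So the mirror of Lemma \ref{orbit}(2) gives
\[
p_{W_1,W'}\,q_{W_2}(S'')=0
\]
unless $S''$ has a finite $W'$-orbit. In that case $S''$ is disjoint from $S(W')$, by Lemma \ref{twist}(1). Moreover the two projections commute, because $z_{W_1}(W')$ is central in $\MM^{W_1\times W'_0}$ for every finite index subgroup $W_0'\le W'$.

Thus the projections $q_W(S')$ with $S(W)=S$ all commute, and they are orthogonal whenever the two target spheres are not disjoint. Consequently the projections $r_{S,S'}=\bigvee_{S(W)=S}q_W(S')$ commute for fixed $S$, and
\[
1\le\sum_{S'}r_{S,S'}\le3N-3.
\]
Dividing by this sum gives a matching $p$. Its entries are projections by Lemma \ref{match}, so $p_{S,S'}=r_{S,S'}\ge q_W(S')$. Both sides sum to $1$ over $S'$, so $p_{S,S'}=q_W(S')$.

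A rose with at most three petals extends to a member of $\RR$. The assertion about rows now follows from Lemma \ref{twmatch}. The assertion about columns is its mirror.
\end{proof}

\begin{proof}[Proof of Theorem \ref{taut}]
We show that all the $p_{S,S'}$ commute. The method is colour refinement, which is familiar for quantum automorphisms of finite graphs \cite{lmr}.

For $a,b,c\in\Sp$ write $\Theta(a,b,c)$ if they are pairwise adjacent but do not form a rose. In that case their mod $2$ homology classes sum to zero. By Lemma \ref{spmatch}, $p_{a,a'}p_{c,c'}=0$ if exactly one of $a\sim c$ and $a'\sim c'$ holds. Likewise $p_{a,a'}p_{b,b'}p_{c,c'}=0$ if exactly one of $\Theta(a,b,c)$ and $\Theta(a',b',c')$ holds. Inserting row and column sums, we get
\begin{equation}\label{refine}
\sum_{c\sim a}p_{c,c'}=\sum_{a'\sim c'}p_{a,a'},\qquad
\sum_{c:\,\Theta(a,b,c)}p_{c,c'}=\sum_{a',b':\,\Theta(a',b',c')}p_{a,a'}p_{b,b'}.
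\end{equation}

Let $\mathcal B=\{S_1,\dots,S_N\}$ be a rose with $N$ petals, with set of half-petals $\mathcal E=\{1,\bar1,\dots,N,\bar N\}$. Its complement is a $3$-sphere with $2N$ holes. The spheres disjoint from $\mathcal B$ and not in it correspond to the partitions of $\mathcal E$ into two parts of size at least two. We call them \emph{splits}.

The \emph{support} of a split is the set of $i$ for which it separates $i$ from $\bar i$. The mod $2$ class of the split is the sum of the classes of these $S_i$. For half-petals $g,h$ of different petals, let $[g,h]$ be the split having $\{g,h\}$ as a part.

The spheres $S_i$ and $[i,\overline{i+1}]$, $i\in\Z/N$, are pairwise adjacent. So their rows generate an abelian von Neumann algebra $\A$. Call $D\subset\Sp$ \emph{known} if $\sum_{c\in D}p_{c,c'}\in\A$ for all $c'$, and call a sphere known if its singleton is. Known sets are closed under complements and intersections. By \eqref{refine}, if $a$ and $b$ are known, then so are $\{c:c\sim a\}$ and $\{c:\Theta(a,b,c)\}$.

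Now let $\mathcal B$ be any rose with $N$ known petals, and fix $i\ne j$. Form a graph on $\mathcal E$ whose edges are the opposite pairs, together with the pairs $\{g,h\}$ for which $[g,h]$ is known and has support different from $\{i,j\}$. We claim:
\begin{quote}
$(*)$ If this graph is connected, every split with support $\{i,j\}$ is known.
\end{quote}
The set of these splits is known, since it consists of the $c$ which are adjacent to every petal and satisfy $\Theta(S_i,S_j,c)$. Such a split is adjacent to one of the above spheres $[g,h]$ exactly when it does not separate $g$ from $h$. Its support tells us which opposite pairs it separates. By connectedness, it is determined by its adjacencies with known spheres. This proves $(*)$.

For the initial rose, the opposite pairs and the pairs $\{i,\overline{i+1}\}$ form a cycle, from which at most one edge is deleted. So all the $[g,h]$ are known.

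Suppose that the petals of $\mathcal B$ and all its splits $[g,h]$ are known. Let $\mathcal B'$ be obtained by a Nielsen move, say by replacing $S_1$ with $[1,2]$. Its half-petals are the two sides $u,\bar u$ of $[1,2]$ together with $2,\bar2,\dots,N,\bar N$. With suitable labels, $S_1$ is the split $[\bar u,2]$ of $\mathcal B'$. The splits $[g,h]$ with $g,h\in\{\bar2,3,\bar3,\dots,N,\bar N\}$ are the same spheres for both roses.

These known splits make the graph in $(*)$ connected for every support other than $\{u,2\}$. A second application of $(*)$ then handles that support. So all the splits $[g,h]$ of $\mathcal B'$ are known.

Nielsen moves reach every rose with $N$ petals, and every non-separating sphere is a petal of one. Hence all the $p_{S,S'}$ lie in $\A$. Their joint spectral measure is concentrated on the automorphisms of $(\Sp,\sim)$, which form the countable group $\G$ by Theorem \ref{graph}. Put $E(\phi)=\bigwedge_Sp_{\phi S,S}$.
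\end{proof}

Theorem \ref{vne} is contained in the following statement.

\begin{prop}\label{furman}
Let $\MM$ be a coupling of $\G$ with a countable group $\Lambda$. There are a homomorphism $\rho\colon\Lambda\to\G$, with finite kernel and image of finite index, and projections $q(\phi)\in\MM$, $\phi\in\G$, of finite trace and with sum $1$, such that
\[
\sigma_{(g,s)}q(\phi)=q(g\phi\rho(s)^{-1}).
\]
\end{prop}
\begin{proof}
Let $e$ and $f$ be positive elements of finite trace whose translates by $\G$ and by $\Lambda$, respectively, sum to $1$. Replacing $\MM$ by the algebra generated by all their translates, we may assume that $\MM_*$ is separable.

Let $\MM_k$ be the fixed algebra of the diagonal action of $\Lambda$ on $\MM^{\bar\otimes k}$, with the trace $\Tr_\Lambda$ and the action of $\G^k$. The element $\sum_s\sigma_s(e\otimes f)$ has trace $\Tr(e)\Tr(f)$, and its translates by the first copy of $\G$ sum to $1$. By symmetry, $\MM_2$ is a coupling of $\G$ with itself. Let $E$ be given by Theorem \ref{taut}. For $i<j$, let $E_{ij}(\phi)\in\MM_3$ be $E(\phi)$ placed in slots $i,j$, and put $E_{ji}(\phi)=E_{ij}(\phi^{-1})$.

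Let $\{i,j,k\}=\{1,2,3\}$ and $x=E_{jk}(\psi)E_{ij}(\phi)E_{jk}(\psi)$. As above, $\MM_3$ is a system for the copy of $\G^2$ acting in slots $i$ and $k$. The translates of $x$ by this group sum to $1$, so $x$ has finite trace by \eqref{unfold}. Hence
\[
\gamma\mapsto\Tr_\Lambda\big(xE_{ik}(\gamma\phi\psi)\big)
\]
is summable on $\G$. It is also invariant under conjugation, as one sees by acting in slots $i,j,k$ with $g$, $\phi^{-1}g\phi$ and $(\phi\psi)^{-1}g\phi\psi$. Since $\G$ is ICC, it vanishes for $\gamma\neq1$. Thus
\[
E_{ij}(\phi)E_{jk}(\psi)=E_{ij}(\phi)E_{jk}(\psi)E_{ik}(\phi\psi).
\]
For $a=E_{12}(\phi)$, $b=E_{23}(\psi)$ and $c=E_{13}(\phi\psi)$, this gives $ab=abc$ and $bc=bca$. So $ab=abca=aba$, and $a$ commutes with $b$. Moreover $E_{13}(\gamma)=\sum_{\phi\psi=\gamma}E_{12}(\phi)E_{23}(\psi)$. Therefore $E_{12}$, $E_{23}$ and $E_{13}$ all commute.

It follows that the left and right normal slices of the $E(\phi)$ generate an abelian subalgebra $L_\infty(Y)\subset\MM$. It is invariant under $\G\times\Lambda$, and $E$ is given by a measurable map $F\colon Y^2\to\G$. Almost everywhere,
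\[
F(gx,hy)=gF(x,y)h^{-1},\quad F(sx,sy)=F(x,y),\quad F(x,y)F(y,z)=F(x,z)
\]
for $g,h\in\G$ and $s\in\Lambda$. By Fubini's theorem, $F(x,y)=\xi(x)\xi(y)^{-1}$ for a $\G$-equivariant map $\xi\colon Y\to\G$. The second identity shows that $\xi(sx)^{-1}\xi(x)$ is a constant $\rho(s)$, and $\rho$ is a homomorphism. Let $q(\phi)$ be the indicator function of $\{\xi=\phi\}$.

By \eqref{unfold}, every $q(\phi)$ has trace $\Tr(e)$. Applying \eqref{unfold} to $\Lambda$, we see that $\ker\rho$ is finite and
\[
[\G:\rho(\Lambda)]\,\Tr(e)=|\ker\rho|\,\Tr(f)<\infty.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
The isomorphism $\theta$ gives an $\LL\Lambda$-$\LL\G_0$-bimodule $\hh$ with dimensions $1/t$ and $t$. For each of the two groups, $\hh$ embeds in a finite multiple of the regular representation. Compressing the projection onto the fibre at the identity shows that $\B(\hh)$ is a coupling of $\G_0$ with $\Lambda$.

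Induce it to a coupling of $\G$ with $\Lambda$, which is a finite direct sum of copies of $\B(\hh)$. Apply Proposition \ref{furman} and restrict to the original summand. We obtain finite rank projections $q(\phi)\in\B(\hh)$, $\phi\in\G$, with sum $1$, which are permuted by $\G_0\times\Lambda$ as in that proposition.

Since $\LL\Lambda$ is a factor, $\Lambda$ is ICC and $\rho$ is injective. Both groups thus permute the indices freely. Hence
\[
t=\sum_{\phi\in\G_0\backslash\G}\operatorname{rank}q(\phi),\qquad
\frac1t=\sum_{\phi\in\G/\rho(\Lambda)}\operatorname{rank}q(\phi).
\]
So $t=1$. The nonzero $q(\phi)$ have rank one, and their indices form a single coset $\G_0\phi=\phi\rho(\Lambda)$. Then $\delta(s)=\phi\rho(s)\phi^{-1}$ is an isomorphism of $\Lambda$ onto $\G_0$.

A unit vector $w\in q(\phi)\hh\subset L^2(\LL\G_0)$ satisfies $\theta(\lambda_s)w=\chi(s)w\lambda_{\delta(s)}$ for some character $\chi$. Thus $w^*w$ is central, and $w$ is a unitary.
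\end{proof}

\section{Remark}
Property (T) is not used in the proof. The hypothesis $N\ge5$ is needed so that the roses in $\RR$ have at least three petals, and our argument does not decide the cases $N=3,4$.

Proposition \ref{depth} does hold for all $N\ge3$, and it gives a quantitative analogue of solidity. A trace preserving embedding of $\LL(H_1\times\dots\times H_k)$ into $\LL\G$, with every $H_i$ non-amenable, makes $\B(\ell_2\G)$ a $k$-system over $\G$. So $k\le2N-4$ for $\G=\Out(\F_N)$, and $k\le2N-3$ for $\G=\Aut(\F_N)$. Both bounds are attained by products of twist groups. This suggests that the method may also apply to W*-superrigidity of $\Aut(\F_N)$, which we have not proved.

\end{document}
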